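# Random-matrix statistics and power spectrum of deterministic quantum cat maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The universal law for the power spectrum, like the Bohigas–Giannoni–Schmit conjecture on which it rests, is a prediction about individual chaotic systems. We prove the conjecture for explicit quantizations of Anosov maps of the torus. These are quantum cat maps of prime dimension $p$, followed by weak kicks given by fixed trigonometric polynomials. The operators contain no random parameter, and the only average is over the position in the spectrum. As $p\to\infty$ along suitable primes, the unfolded eigenphases converge to the GOE bulk process for one kick, and to the GUE bulk process for a cycle of three kicks. Convergence of the power spectrum follows. The proof shows that the kick, written in the eigenbasis of the cat map, is locally a Wigner matrix. The independence of its entries comes from the Riemann hypothesis over finite fields.

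## 1. Introduction

Riser, Osipov and Kanzieper [1] expressed the power spectrum of large random unitary matrices through a fifth Painlevé transcendent. They predicted that the same law governs quantum systems with chaotic classical dynamics and broken time-reversal symmetry. The prediction relies on the Bohigas–Giannoni–Schmit (BGS) conjecture [2], according to which the local level statistics of such systems are those of random matrices. In this paper we prove the BGS conjecture for a family of deterministic systems.

We first recall the status of the conjecture (Section 1.1) and then introduce the systems (Section 1.2).

### 1.1. Universality in quantum chaos

The conjecture is supported by numerics, by periodic-orbit theory [3] and by supersymmetric calculations for quantum graphs [4]. The mathematical theorems concern random operators. Microscopic universality is known for Wigner matrices [5] and, recently, for random regular graphs of fixed degree [6]. Random-matrix fluctuations of smoothed level counts have been obtained for random quantum graphs [7] and for randomly perturbed Schrödinger operators with Anosov dynamics [8].

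We know of no deterministic system with a chaotic classical limit whose microscopic statistics have been proved to be those of random matrices. The problem is described as open in [7, 9].

### 1.2. Kicked cat maps: definition and early results

Let $B=(b_{ij})\in SL_2(\mathbb Z)$ be hyperbolic and let $p\nmid b_{12}$ be an odd prime. Write $\mathrm e_p(x)=e^{2\pi ix/p}$; divisions inside $\mathrm e_p$ are performed in $\mathbb F_p$. The quantum cat map [10] acts on $\mathbb C^{\mathbb F_p}$ by the kernel

$$U_B(x,y)=p^{-1/2}\,\mathrm e_p\Big(-\frac{b_{22}x^2-2xy+b_{11}y^2}{2b_{12}}\Big).$$

Up to a phase, it is the unique unitary operator with $U_BT(v)U_B^{-1}=T(Bv)$, where

$$T(v)\psi(x)=\mathrm e_p\big(v_2(x+v_1/2)\big)\,\psi(x+v_1)$$

are the Weyl operators. The Planck constant is $\hbar=1/2\pi p$. For a function $g$ on $\mathbb R/\mathbb Z$, let $g(\hat x)$ be multiplication by $g(x/p)$.

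**Definition 1.1.** The cat map with real kicks $g_1,\dots,g_q$ of strength $\lambda$ is

$$U_p=U_Be^{i\epsilon g_q(\hat x)}\cdots U_Be^{i\epsilon g_1(\hat x)},\qquad \epsilon=2\pi\lambda p^{-1/2}. \tag{1.1}$$

Its unfolded spectrum is the multiset

$$\mathcal X_p=\{x\in\mathbb R:\ e^{i\theta+2\pi ix/p}\text{ is an eigenvalue of }U_p\},$$

where $\theta$ is uniform on $[0,2\pi)$. ∎

Thus $\mathcal X_p$ is a stationary point process of unit intensity, obtained by translating one deterministic sequence. The classical kicks have size $O(\lambda\hbar^{3/2})$. For the values of $\lambda$ used below, $U_p$ is therefore a quantization of the Anosov map $B^q$, up to a choice of origin on the torus.

Without kicks, the spectrum is far from that of a random matrix [11]. Numerical work showed that kicks restore random-matrix statistics [12]. Keating and Mezzadri [13] explained this, and the resulting symmetry class, by the breaking of arithmetic "pseudo-symmetries".

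Matrix elements in the arithmetic eigenbasis of $U_B$ are exponential sums [14]. Kurlberg and Rudnick [15] conjectured that the diagonal ones are governed by independent Sato–Tate variables, and Katz [16] developed an equidistribution theory for sums of this type. We apply his theory to all the off-diagonal elements at once.

## 2. Main results and discussion

We denote by $\mathrm{Sine}_1$ and $\mathrm{Sine}_2$ the GOE and GUE bulk processes of unit intensity. A prime is *split* if $B$ is diagonalizable over $\mathbb F_p$. For such a prime, set

$$m_p=(p-1)/\mathrm{ord}_p(B).$$

A kick is *admissible* if it is a real trigonometric polynomial of mean zero that is neither even nor odd. The last condition breaks parity.

### 2.1. Main results

**First (main) result.**—The kicked cat maps obey the BGS conjecture.

**Theorem 2.1 (Universality).** *Fix a hyperbolic $B$ and one of the following sets of kicks:*

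- *(O) $q=1$ and $g_1$ is admissible; put $\beta=1$.*
- *(U) $q=3$ and $g_1,g_2,g_3$ are admissible, with no frequency shared by two of them; put $\beta=2$.*

*Let $p\to\infty$ along split primes, and let $\lambda=\lambda_p\to\infty$ satisfy*

$$m_p\le\lambda_p\le(\log p)^{10^{-4}}. \tag{2.1}$$

*Then $\mathcal X_p$ converges in distribution, in the vague topology, to $\mathrm{Sine}_\beta$.*

An example is $g_j(x)=\cos2\pi jx+\sin2\pi jx$ with $\lambda_p=\log\log p$. For the proof, see Sections 3–6.

**Second result.**—There are infinite sequences of primes to which Theorem 2.1 applies.

**Proposition 2.2.** *(i) For at least one of the matrices*

$$\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad\begin{pmatrix}10&3\\3&1\end{pmatrix},\qquad\begin{pmatrix}26&5\\5&1\end{pmatrix},$$

*infinitely many split primes have $m_p\le2$.*

*(ii) Under the generalized Riemann hypothesis, for every hyperbolic $B$, all split primes outside a set of density zero have $m_p\le\log\log p$.*

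Part (ii) is a theorem of Kurlberg [17]. Part (i) is unconditional and follows by the method of Heath-Brown [18]; see Appendix A.

**Third result.**—Let $(s_j)_{j\in\mathbb Z/p}$ be the consecutive unfolded spacings of $U_p$. For $L>0$ and uniform $j$, put $\varepsilon_\ell=\sum_{i=1}^{\ell}\min(s_{j+i},L)$. Following [1], the power spectrum of a block of $N$ levels is

$$S_N^{p,L}(\omega)=\frac1{N\langle\varepsilon_1\rangle^2}\sum_{\ell,\ell'=1}^N\mathrm{cov}(\varepsilon_\ell,\varepsilon_{\ell'})\,e^{i\omega(\ell-\ell')}.$$

Let $S_N^{(\beta)}$ be the same quantity for the uncapped spacings of $\mathrm{Sine}_\beta$.

**Corollary 2.3 (Power spectrum).** *In the setting of Theorem 2.1, the empirical distribution of $(s_{j+1},\dots,s_{j+N})$ converges to that of $N$ consecutive spacings of $\mathrm{Sine}_\beta$. In particular,*

$$\lim_{L\to\infty}\lim_{p\to\infty}S_N^{p,L}(\omega)=S_N^{(\beta)}(\omega).$$

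**Remark 2.4.** The remaining limit $N\to\infty$ concerns only the sine process, and we quote it. For $\beta=2$ and $0<\omega<\pi$, it is identified in [19, 20] with the Painlevé V law of [1]. For $\beta=1$, see [21]. ∎

### 2.2. Discussion

The proof has three steps.

1. In the eigenbasis of $U_B$, the matrix elements of the kick near a uniformly chosen level are asymptotically independent (Section 3).
2. The local spectrum of $U_p$ is determined by a window of $O(\lambda^{1000})$ levels. It is therefore described by a Rosenzweig–Porter matrix $D+\lambda W$, with $D$ a rigid lattice of levels and $W$ a Wigner matrix (Section 4).
3. This matrix has sine statistics as $\lambda\to\infty$ (Section 5).

The scale $\epsilon\sim p^{-1/2}$ is the one at which a matrix element of the kick equals the level spacing. In case (O), an antiunitary pseudo-symmetry makes $W$ real. Three different kicks destroy it.

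The theorem has definite limits. The kick must be classically small, so a nonlinear perturbation of fixed size is not covered. The dimension must be a split prime at which $B$ has nearly maximal order. We do not control very rare large spacings, which is why Corollary 2.3 has the cap $L$. The exponent in (2.1) has not been optimized.

Below, $m=m_p$ and $M=p-1$. Constants may depend on $B$ and the kicks. Rescaling $\lambda$ by a constant, we assume $\sum_j\int g_j^2=1$.

## 3. Matrix elements of the kick

### 3.1. A real eigenbasis

Conjugate by the quantization of an element of $SL_2(\mathbb F_p)$ that diagonalizes $B$. Up to a phase, we may then assume

$$U_B\psi(x)=\psi(\gamma x),$$

where $\gamma\in\mathbb F_p^\times$ has order $M/m$. The operator $e^{2\pi il\hat x}=T(0,l)$ becomes $T(lv)$. Here $v_1v_2\neq0$, since $(0,1)$ is not an eigenvector of $B$ modulo $p$. We keep the notation $g(\hat x)$ for the conjugated operators.

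Each nontrivial multiplicative character $\chi$ gives an eigenvector $M^{-1/2}\chi$ with eigenvalue $\chi(\gamma)$. Two *exceptional* vectors, the normalized trivial character and $\delta_0$, complete the basis. The substitution $x=lv_1(y-1)/2$ gives

$$\frac1M\langle\chi,T(lv)\chi'\rangle=\frac{\sqrt p}{M}(\bar\chi\chi')(lv_1/2)\,S(\chi,\chi';l^2v_1v_2), \tag{3.1}$$

where

$$S(\chi,\chi';Q)=p^{-1/2}\sum_{y\ne\pm1}\bar\chi(y-1)\chi'(y+1)\,\mathrm e_p(Qy/2).$$

By Weil's bound, $|S|\le2$. Matrix elements involving $\delta_0$ are also $O(p^{-1/2})$.

Replacing $l$ by $-l$ multiplies (3.1) by $(\bar\chi\chi')(-1)$. Hence $\cos2\pi l\hat x$ connects only characters of equal parity, and $\sin2\pi l\hat x$ only characters of opposite parity.

The antiunitary involution

$$\mathcal T\psi(x)=p^{-1/2}\sum_y\mathrm e_p(xyv_2/v_1)\,\overline{\psi(y)}$$

satisfies $\mathcal TT(lv)\mathcal T=T(-lv)$, so it commutes with every real $g(\hat x)$. It multiplies each nontrivial character by a normalized Gauss sum. We can therefore choose phases $\zeta_\chi$ such that $\phi_\chi=\zeta_\chi M^{-1/2}\chi$ is $\mathcal T$-invariant. Each phase is determined up to a sign, and we take these signs independent and uniform. This is only a choice of basis.

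Now let $\chi$ be a uniformly chosen character. For characters $a,b$ and $1\le l<p/2$, define

$$X^l_{ab}=\frac M{\sqrt p}\,\big\langle\phi_{\chi a},(\cos2\pi l\hat x+\sin2\pi l\hat x)\,\phi_{\chi b}\big\rangle,$$

and set $X^l_{ab}=0$ if $\chi a$ or $\chi b$ is trivial. Then $X^l_{ab}=X^l_{ba}\in[-2,2]$. Apart from the excluded $\chi$,

$$X^l_{ab}=\bar\zeta_{\chi a}\zeta_{\chi b}\,w^l_{ab}\,S(\chi a,\chi b;l^2v_1v_2), \tag{3.2}$$

where $|w^l_{ab}|=1$ and $w^l_{ab}$ does not depend on $\chi$. We call $(l,\{a,b\})$ the *label* of $X^l_{ab}$.

### 3.2. Independence

Let $\xi^l_{ab}=\xi^l_{ba}$ be independent variables, one for each label, with the semicircle law on $[-2,2]$.

**Proposition 3.1.** *There is an absolute constant $C$ such that, for all large $p$, all $k$ and any $k$ labels, repetitions allowed,*

$$\Big|\,\mathbb E\prod_{i=1}^kX^{l_i}_{a_ib_i}-\mathbb E\prod_{i=1}^k\xi^{l_i}_{a_ib_i}\Big|\le C^kp^{-1/2}.$$

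We use the following results of Katz [16]. They concern semisimple perverse sheaves $\mathsf N$ on $\mathbb G_m/\mathbb F_p$ that are pure of weight zero and have no Kummer constituent. Write $\hat{\mathsf N}(\chi)$ for the Mellin transform of the trace function and $\mathrm{rk}\,\mathsf N$ for the generic rank.

- **(K1)** [Chapters 2–6.] Middle convolution is a Tannakian tensor product, and $\dim\mathsf N$ is the Euler characteristic. Thus $\mathsf N$ has reductive groups $G_{\rm geom}\subset G_{\rm arith}\subset GL_{\dim\mathsf N}$. Call $\chi$ good if it cancels no tame character of $\mathsf N$ at $0$ or $\infty$. For good $\chi$ there is a unitary conjugacy class in $G_{\rm arith}$ whose trace in each representation is the Mellin transform of the corresponding object. For every $\chi$, $|\hat{\mathsf N}(\chi)|\le\dim\mathsf N$.
- **(K2)** [Chapters 7 and 28.] If $\mathsf N$ has no $G_{\rm geom}$-invariants, then $|\mathbb E\,\hat{\mathsf N}(\chi)|\le p^{-1/2}\,\mathrm{rk}\,\mathsf N$. Also $\mathrm{rk}(\mathsf N*\mathsf N')\le\mathrm{rk}\,\mathsf N\,\dim\mathsf N'+\mathrm{rk}\,\mathsf N'\,\dim\mathsf N$.
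- **(K3)** [Corollary 8.3.] Suppose $\mathsf N$ is geometrically irreducible and is not geometrically isomorphic to any nontrivial multiplicative translate of itself. Then the identity component of $G_{\rm geom}$ acts irreducibly.

*Proof of Proposition 3.1.* **(i) One label.** Put $Q=l^2v_1v_2$ and $t=(y+1)/(y-1)$. Then

$$S(\chi a,\chi b;Q)=p^{-1/2}\sum_{t\neq0,1}\chi(t)\;b(t)\,(\bar ab)\Big(\frac2{t-1}\Big)\,\mathrm e_p\Big(\frac Q2\,\frac{t+1}{t-1}\Big).$$

Up to sign, this is the Mellin transform of an irreducible object $\mathsf N$ of generic rank one. It is tame at $0$ and $\infty$, and its only other singularity is at $t=1$, with Swan conductor one. Hence $\dim\mathsf N=2$, and the bad characters are $\bar a$ and $\bar b$.

A nontrivial translation moves the singularity at $1$. By (K3), $G_{\rm geom}\supset SL_2$. The adjoint object $\mathrm{Ad}\,\mathsf N$ is therefore geometrically irreducible, with Mellin transform $|S|^2-1$ at good $\chi$.

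**(ii) Two labels.** We show that different labels have geometrically non-isomorphic adjoints. Expand $p|S|^2$ as a sum over $y,y'$. For $y\neq y'$, substitute

$$s=\frac{y'-1}{y-1},\qquad t=\frac{y+1}{y'+1},\qquad\text{so that}\quad y-y'=-\frac{2(1-s)(1-t)}{1-st}.$$

Collect terms according to $z=st$. For good $\chi$ we obtain

$$|S|^2-1=\frac1p\sum_{z\ne0,1}\chi(z)\mathcal K(z)+O(1/p), \tag{3.3}$$

where

$$\mathcal K(z)=\mathrm e_p\Big(-Q\frac{1+z}{1-z}\Big)\,(ab)\Big(\frac{1-z}Q\Big)\,\mathrm{Kl}_{a,b}\Big(\frac{Q^2z}{(1-z)^2}\Big)$$

and $\mathrm{Kl}_{a,b}(x)=\sum_{st=x}a(s)b(t)\,\mathrm e_p(s+t)$. The terms with $s=1$ or $t=1$, added to complete the Kloosterman sum, contribute $O(1/p)$ to (3.3) for good $\chi$ and $O(1)$ for bad $\chi$.

The Kloosterman sheaf is geometrically irreducible, lisse of rank two on $\mathbb G_m$, and pure of weight one. It is tame at $0$ with characters $a,b$. At infinity, wild inertia acts through the characters $\mathrm e_p(\pm2\sqrt x)$ [22, 7.4.1 and 10.4.5].

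Its pullback by the quadratic map $z\mapsto Q^2z/(1-z)^2$ remains irreducible. Otherwise it would be isomorphic to its twist by the quadratic character of this cover. That character ramifies at $x=-Q^2/4$, where the sheaf is lisse, so this is impossible.

Thus $\mathcal K$ comes from a geometrically irreducible sheaf of bounded conductor. Its monodromy at $z=0$ determines $\{a,b\}$. At $z=1$, wild inertia acts through the trivial character and through $\mathrm e_p(-4Q/(1-z))$, which determines $Q$ and hence $l$.

For two different labels, Deligne's theorem [23] now gives $\sum_z\mathcal K(z)\overline{\mathcal K'(z)}=O(p^{3/2})$. By (3.3) and Parseval's identity,

$$\mathbb E\,(|S|^2-1)(|S'|^2-1)=O(p^{-1/2}).$$

If the adjoints were geometrically isomorphic, their convolution would have a one-dimensional space of $G_{\rm geom}$-invariants. By (K1) and (K2), the same average would then have modulus $1+O(p^{-1/2})$. For large $p$ this is a contradiction.

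**(iii) Many labels.** Take the direct sum of the objects attached to $r$ different labels. Its group $G_{\rm geom}$ maps onto each factor of $PGL_2^r$. Every automorphism of $PGL_2$ is inner, so (ii) and Goursat's lemma show that it maps onto each pair of factors. By Ribet's lemma [24, §1.8], it maps onto $PGL_2^r$. Taking commutators, $G_{\rm geom}\supset SL_2^r$.

**(iv) Moments.** Regard the monomial as a multigraph with edges $\{a_i,b_i\}$. If some vertex has odd degree, the random signs make the first expectation zero, and the second is zero as well.

Otherwise, orient the edges so that in-degrees equal out-degrees. Since $X^l_{ab}$ is real, each factor can be written by (3.2) or by its conjugate, according to the orientation. The phases $\zeta$ cancel. The monomial becomes a unimodular constant times a product of $k$ factors $S$ or $\bar S$. Up to sign, this product is the Mellin transform of a convolution of dimension $2^k$ and generic rank at most $k2^{k-1}$.

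If some label has odd multiplicity, the centre of its copy of $SL_2$ acts nontrivially. There are no invariants, and (K2) applies.

If all multiplicities are even, say $2j_1,\dots,2j_r$, the monomial equals $\prod|S_i|^{2j_i}$. The space of $SL_2^r$-invariants has dimension equal to the product of the Catalan numbers $C_{j_i}$, and $GL_2^r$ acts trivially on it. That product is the semicircle moment. Apply (K2) to the complementary representation.

In both cases, the at most $2k$ bad characters contribute $O(k2^k/p)$. □

## 4. Reduction to a finite window

### 4.1. The effective matrix

We unfold by $M$ instead of $p$, which does not affect the limit. Write the reference phase as $\theta=\arg\chi(\gamma^q)+2\pi u/M$, with $u$ uniform on $[0,M)$ and independent of $\chi$. All estimates will be uniform in $u$, so we fix it. Define $d_a\in[-M/2,M/2)$ by

$$a(\gamma)^q=e^{2\pi i(d_a+u)/M}.$$

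These are the unperturbed unfolded levels, and they do not depend on $\chi$. The two exceptional vectors share one level, which we call $d_*$.

We have $a(\gamma)=e^{2\pi i(j+(d_a+u)/M)/q}$ for a unique $j\in\mathbb Z/q$. The *class* $[a]$ is the pair $(a(-1),j)$, so there are $r=2q$ classes. For each parity, the values $a(\gamma)$ are equally spaced and are taken equally often, at most $m$ times. Hence, for every class $c$ and every interval $I\subset[-M/2,M/2)$,

$$\#\{a\in c:d_a\in I\}=|I|/r+O(\lambda). \tag{4.1}$$

Set $F=\sum_jU_B^{1-j}g_j(\hat x)U_B^{j-1}$. Its summands are bounded and their commutators are $O(1/p)$. Therefore

$$U'=U_B^q\,\frac{1+i\epsilon F/2}{1-i\epsilon F/2}\qquad\text{satisfies}\qquad\|U_p-U'\|=O(\lambda^3p^{-3/2}).$$

The eigenvalues of two unitary matrices can be matched to within the norm of their difference [25]. We may thus replace $U_p$ by $U'$, moving the unfolded levels by $O(\lambda^3p^{-1/2})$.

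Let $D$ be the diagonal matrix of unperturbed levels, and let $W=Mp^{-1/2}F$, written in the eigenbasis. All entries of $W$ are $O(1)$. Write $g_j=\sum_l(c^+_{jl}\cos2\pi lx+c^-_{jl}\sin2\pi lx)$. Outside the exceptional rows and columns,

$$W_{ab}=\sum_j\kappa_{ab}^{\,j-1}\sum_lc^{\pm}_{jl}X^l_{ab},\qquad\kappa_{ab}=(\bar ab)(\gamma), \tag{4.2}$$

where $\pm=(ab)(-1)$. Since the kicks share no frequency, Proposition 3.1 gives $\mathbb E|W_{ab}|^2=s_{ab}+O(p^{-1/2})$, where

$$s_{ab}=\sum_{j,l}(c^\pm_{jl})^2>0.$$

The Cayley form shows that $x$ is an unfolded level of $U'$ exactly when the equation

$$\Big[\sin\frac{\pi(D-x)}M+\frac{\pi\lambda}M\cos\frac{\pi(D-x)}M\;W\Big]\psi=0 \tag{4.3}$$

has a nonzero solution. The multiplicity is the dimension of the solution space.

### 4.2. Removing distant levels

Let $H_k$ be the compression of $D+\lambda W$ to the levels with $|d_a|\le k$, and put

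$$K=\lambda^{1000}.$$

Call two multisets *$\delta$-close on an interval* if there is a partial matching between them that covers all their points in the interval and moves each point by at most $\delta$.

**Lemma 4.1.** *Fix $A>0$. With probability $1-O(K^{-1/40})$, the unfolded spectrum of $U'$ and the spectrum of $H_K$ are $O(K^{-1/40})$-close on $[-A,A]$.*

*Proof.* Use the scales $k=K,K^2,K^4,\dots$, up to the last one not exceeding $p^{1/2}$. At each scale we compare $H_k$ with $H_{k^2}$, except at the last, where we compare $H_k$ with (4.3). We prove closeness $k^{-1/40}$ on $[-A-1,A+1]$, outside probability $O(k^{-1/40})$. Summing over the scales then proves the lemma.

The level $d_*$ lies within the last scale with probability $O(p^{-1/2})$, and we discard this event. Let $I=\{|d_a|\le k\}$, and let $O$ be the remaining indices of the larger problem. Put

$$\Lambda=1+|D|,\qquad Y=\lambda\Lambda^{-1/2}W\Lambda^{-1/2},$$

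restricted to $I\cup O$. By (4.1), $\sum\Lambda_a^{-1}\le C\lambda\log k$, so

$$\|Y\|\le C\lambda^2\log k. \tag{4.4}$$

The exceptional rows and columns occur only at the last scale, and they contribute at most $k^{-1/3}$ to $Y$ in norm. We omit them from the following two moment estimates.

**(a) Norm of an outer block.** For the ideal variables $\xi$, the expectation of $W_{ab}W_{bc}W_{ce}W_{ea}$ vanishes unless $a=c$ or $b=e$. Let $O'$ be any set of indices with $|d_a|>k_1\ge k^{1/10}$. Proposition 3.1 and the bound $p^{-1/2}\le1/k$ give, for $k_1\le k$,

$$\mathbb E\operatorname{Tr}Y_{O'O'}^4\le C\lambda^4(\log k)^4/k_1.$$

Apply this to $O$, and to $I'=\{k^{1/10}<|d_a|\le k\}$. By Markov's inequality, outside probability $O(k^{-1/40})$,

$$\|Y_{OO}\|\le Ck^{-1/6},\qquad\|Y_{I'I'}\|\le1/4. \tag{4.5}$$

**(b) The second-order term.** For $c\in O$, let $R_c(x)=(d_c-x)^{-1}$; at the last scale use $R_c(x)=\frac\pi M\cot\frac{\pi(d_c-x)}M$ instead. Put $J(x)=\Lambda R(x)$. For bounded $x$, we have $\|J(x)\|\le2$ and $\|J(x)-J(0)\|\le C/k$.

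The function $R_c(0)$ is odd in $d_c$. Summation by parts and (4.1) give $\sum_{c\in O}s_{ac}R_c(0)=O(\lambda/k)$. For $a,b\in I$ and distinct $c,c'\in O$, Proposition 3.1 gives

$$\mathbb E\,W_{ac}W_{cb}W_{bc'}W_{c'a}=\mathbf 1_{a=b}\,s_{ac}s_{ac'}+O(p^{-1/2}).$$

Consequently

$$\mathbb E\Big|\sum_{c\in O}W_{ac}R_c(0)W_{cb}\Big|^2\le C(\log k)^2/k.$$

Sum over $a,b$ with weights $\lambda^4\Lambda_a^{-1}\Lambda_b^{-1}$. Outside probability $O(k^{-1/40})$, we get

$$\|Y_{IO}J(0)Y_{OI}\|\le Ck^{-1/6}. \tag{4.6}$$

**(c) Elimination of $O$.** Let $|x|\le A+3$. By (4.5), the outer equations can be solved uniquely. The levels of the larger problem are then the points where

$$\mathcal H(x)=D_I(x)+\lambda W_{II}-\Lambda^{1/2}Y_{IO}\big(1+J(x)Y_{OO}\big)^{-1}J(x)Y_{OI}\Lambda^{1/2}$$

is singular, with the same multiplicities. Here $D_I(x)=D_I-x$, or $\frac M\pi\tan\frac{\pi(D_I-x)}M$ at the last scale.

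The matrix $\mathcal H(x)$ is Hermitian. Since $R'\ge0$, differentiation gives $\mathcal H'(x)\le-1$. By (4.4)–(4.6), with $\delta=k^{-1/7}$,

$$H_k-\delta\Lambda-x\le\mathcal H(x)\le H_k+\delta\Lambda-x. \tag{4.7}$$

**(d) Displacement of the levels.** Let $|t|\le\delta$, and let $\psi$ be a unit eigenvector of $H_k+t\Lambda$ whose eigenvalue $\nu$ satisfies $|\nu|\le A+3$. Put $\phi=\Lambda^{1/2}\psi$. On $I'$ the eigenvalue equation reads

$$\big((d_a-\nu)/\Lambda_a+t\big)\phi_a+(Y\phi)_a=0,$$

and the coefficient of $\phi_a$ has modulus at least $3/4$. By (4.5), $\|\phi_{I'}\|\le2\|Y\|\,\|\phi_{I\setminus I'}\|$. Also $\|\phi_{I\setminus I'}\|^2\le2k^{1/10}$. Hence

$$\langle\psi,\Lambda\psi\rangle\le k^{1/9}.$$

So each ordered eigenvalue $\nu_i(t)$ of $H_k+t\Lambda$ moves at speed at most $k^{1/9}$ while it lies in $[-A-3,A+3]$.

The $i$-th eigenvalue of $\mathcal H(x)$ is strictly decreasing in $x$. By (4.7), it lies between $\nu_i(-\delta)-x$ and $\nu_i(\delta)-x$. Match its zero with $\nu_i(0)$. This covers all points of both spectra in $[-A-1,A+1]$ and moves them by at most $\delta k^{1/9}\le k^{-1/40}$. □

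### 4.3. Comparison with a Wigner matrix

Define $\tilde H=D+\lambda\tilde W$ on $\{|d_a|\le K\}$ by making two changes in (4.2). Replace $X$ by $\xi$, and replace $\kappa_{ab}$ by the nearest $q$-th root of unity. That root depends only on $[a]$ and $[b]$. For real $f\in C_c^\infty(\mathbb R)$, put

$$\Phi(H)=\exp\big(i\operatorname{Tr}f(H)\big).$$

**Lemma 4.2.** $\mathbb E\,\Phi(H_K)-\mathbb E\,\Phi(\tilde H)\to0$.

*Proof.* Exceptional vectors enter the window with probability $O(K/p)$. The change in $\kappa_{ab}$ is $O(K/p)$ and is negligible.

We are left with one bounded function of $R=O(K^2)$ variables in $[-2,2]$, evaluated at $X$ and at $\xi$. By the Hoffman–Wielandt inequality, its Euclidean Lipschitz constant is $O(\lambda\sqrt K)$.

Approximate it by its Bernstein polynomial of degree $k=\lceil K^4\rceil$ in each variable. The uniform error is $O(\lambda\sqrt{KR/k})=O(\lambda K^{-1/2})$. The polynomial has total degree at most $Rk$, and the sum of the moduli of its coefficients is at most $(3/2)^{Rk}$. By Proposition 3.1, its two expectations differ by at most $C^{Rk}p^{-1/2}$. This tends to zero, because (2.1) gives $Rk=O(K^6)=o(\log p)$. □

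## 5. Universality in the effective model

Let $H=D+\lambda W$, where $\lambda\to\infty$ and $K=\lambda^{1000}$. In this section we assume the following, with $c_0>0$ fixed.

- The levels $d_a\in[-K,K]$ are divided into $r$ classes that satisfy (4.1) on $[-K,K]$.
- $W$ is Hermitian. Its entries on and above the diagonal are independent, centred and uniformly subgaussian, with variances at least $c_0$.
- For $a\neq b$, the numbers $s_{ab}=\mathbb E|W_{ab}|^2$ and $t_{ab}=\mathbb EW_{ab}^2$ depend only on the classes, and $r^{-1}\sum_{c'}s_{cc'}=1+O(1/\lambda)$.
- If $\beta=1$, then $W$ is real. If $\beta=2$, then
$$r^{-1}\sum_{c'}|t_{cc'}|\le1-c_0\quad\text{for every class }c. \tag{5.1}$$

**Proposition 5.1.** *Under these assumptions, the spectrum of $H$ converges in distribution to $\mathrm{Sine}_\beta$.*

We follow the three-step strategy of [5]; related results for weakly deformed Wigner matrices appear in [26]. One extra estimate is needed, because in case (U) the entries within a class remain real. It is modelled on the two-resolvent bounds of [27].

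Set $n=\lambda^2$ and $G(z)=(H-z)^{-1}$. Write $|G|=(G^*G)^{1/2}$, and let $E_c$ be the projection onto class $c$. The notation $U\prec V$ means that, for each $\varepsilon>0$, the bound $|U|\le n^\varepsilon V$ fails with probability smaller than every negative power of $n$. Such exceptional events are negligible below, since $\|G(z)\|\le1/|\mathrm{Im}\,z|$.

### 5.1. Local law

**Lemma 5.2.** *Fix $\varepsilon>0$. Let $z=E+i\eta$ with $|E|\le K^{0.9}$ and $n^\varepsilon\le\eta\le K^{0.9}$. Put $\Psi=\eta^{-1/2}+\lambda^{-1}$ and $m_a=(d_a-z-i\pi n)^{-1}$. Then, simultaneously for all such $z$,*

$$\operatorname{Tr}E_cG-i\pi/r\prec\Psi,\qquad G_{aa}-m_a\prec n|m_a|^2\Psi. \tag{5.2}$$

*Proof.* For $\mathrm{Im}\,w\ge n$ and $|w|\le3K^{0.9}$, (4.1) gives

$$\sum_{a\in c}\frac1{d_a-w}=\frac{i\pi}r+O(1/\lambda),\qquad\sum_{a\in c}\frac1{|d_a-w|^2}=\frac{\pi/r+O(1/\lambda)}{\mathrm{Im}\,w}. \tag{5.3}$$

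Let $\sigma_c=\sum_{c'}s_{cc'}\operatorname{Tr}E_{c'}G$. Work on the event that $|\sigma_c-i\pi|\le1$ for all $c$. Schur's formula reads

$$G_{aa}^{-1}=d_a-z+\lambda W_{aa}-n\sum_{b,b'\neq a}W_{ab}G^{(a)}_{bb'}W_{b'a},$$

where $G^{(a)}$ is the resolvent of the minor.

The difference $G-G^{(a)}$ has rank one and norm at most $2/\eta$. The conditional mean of the quadratic form is therefore $\sigma_{[a]}+O(1/\eta)$. By the Hanson–Wright inequality, its fluctuation is $\prec\|G^{(a)}\|_{\rm HS}$. On our event,

$$\|G^{(a)}\|_{\rm HS}^2=\eta^{-1}\,\mathrm{Im}\operatorname{Tr}G^{(a)}\le C/\eta.$$

Thus

$$G_{aa}^{-1}=d_a-z-n\sigma_{[a]}+O_\prec(n\Psi).$$

Invert, sum over a class, and use (5.3) with $w=z+n\sigma_c$. This gives the first estimate in (5.2). Hence $\sigma_c-i\pi\prec\Psi$, which gives the second.

At $\eta=K^{0.9}$ the event holds with overwhelming probability, by $\|\lambda W\|\prec\lambda K^{1/2}$ and the resolvent identity. We have just improved its defining bound to $o(1)$. Continuity in $\eta$, along a polynomially fine grid, extends it to the whole domain. □

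For $n^\varepsilon\le\eta\le K^{0.9}$, the spectral theorem gives

$$|G(i\eta)|\le C\sum_{j\ge0:\ 2^j\eta\le K^{0.9}}\mathrm{Im}\,G(i2^j\eta)+CK^{-0.9}. \tag{5.4}$$

Define $\mu_a^2=|d_a-i\pi n|^{-1}+K^{-0.9}$. Then (5.2), (5.4) and the Cauchy–Schwarz inequality give

$$|G(i\eta)|_{aa}\prec\mu_a^2,\qquad G_{ab}(i\eta)\prec\mu_a\mu_b. \tag{5.5}$$

By (4.1),

$$\sum_a\mu_a^k\le Cn^{1-k/2}\qquad(3\le k\le6). \tag{5.6}$$

Since $\lambda\mu_a\mu_b=O(1/\lambda)$, the resolvent expansion shows that (5.5) persists if one entry of $W$, together with its conjugate, is changed by at most $n^{1/10}$. This justifies the Taylor remainder bounds below.

### 5.2. Breaking of time reversal

**Lemma 5.3.** *Let $\beta=2$, $\eta_0=n^{1/10}$ and $\Gamma=|G(i\eta_0)|^{1/2}$. Define*

$$\mathcal Q=\sup_A\mathbb E\,\|\Gamma A\Gamma^{T}\|_{\rm HS}^2,$$

*where $A$ ranges over deterministic diagonal matrices with $\|A\|\le1$. Then $\mathcal Q\le n^{-1/2+o(1)}$.*

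*Proof.* Let $z,z'$ be purely imaginary, with moduli in $[\eta_0,K^{0.9}]$. Write $G=G(z)$, $G'=G(z')$ and $Z=GAG'^T$. Define $m_a,m'_a$ as in Lemma 5.2, replacing $i\pi$ by $-i\pi$ in the lower half-plane. We take $\mathrm{Im}\,z>0$; the other case is the same.

Each of $G,G'$ has the form $\Gamma O\Gamma$ with $\|O\|\le1$, and $\|\Gamma\|^2\le1/\eta_0$. For any deterministic diagonal contraction $A'$, the Cauchy–Schwarz inequality therefore gives

$$\mathbb E|\operatorname{Tr}A'Z|\le\mathcal Q,\qquad\mathbb E|\operatorname{Tr}A'G'E_cZ|+\mathbb E|\operatorname{Tr}A'G^TE_cZ|\le2\mathcal Q/\eta_0. \tag{5.7}$$

Let $\mathsf m=\mathrm{diag}(m_a)$ and insert the identity $G=\mathsf m-\mathsf m(\lambda W+i\pi n)G$ into $Z$. Use the expansion

$$\mathbb E\,W_{ab}h=s_{ab}\,\mathbb E\,\partial_{ba}h+t_{ab}\,\mathbb E\,\partial_{ab}h+\text{remainder},$$

where $\partial_{ab}=\partial/\partial W_{ab}$ and the remainder is controlled by second derivatives of $h$. The result is

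$$\begin{aligned}\mathbb EZ_{aa}=m_aA_{aa}\mathbb EG'_{aa}+nm_a\,\mathbb E\Big[&(\sigma_{[a]}-i\pi)Z_{aa}+G'_{aa}\sum_bt_{ab}Z_{bb}\\&+\sum_b(s_{ab}G'_{ab}+t_{ab}G_{ba})Z_{ba}\Big]+\rho_a.\end{aligned} \tag{5.8}$$

By (5.5), $Z_{ba}\prec\mu_a\mu_b$, and each derivative in the entry $(a,b)$ adds a factor $\lambda\mu_a\mu_b$. Including the correction for $b=a$, (5.6) gives

$$\sum_a|\rho_a|\le n^{o(1)}\Big(\lambda^3\sum_{a,b}\mu_a^5\mu_b^3+n\sum_a\mu_a^6\Big)\le n^{-1/2+o(1)}.$$

Multiply (5.8) by $A'_{aa}$ and sum over $a$. The first term contributes at most $n^{-1+o(1)}$. Since $n|m_a|\le1$, (5.2) and (5.7) control the term with $\sigma_{[a]}-i\pi$, the last sum, and the replacement of $G'_{aa}$ by $m'_a$. With $y_c=\mathbb E\operatorname{Tr}E_cZ$, we obtain

$$\mathbb E\operatorname{Tr}A'Z=\sum_{c'}\Big(n\sum_aA'_{aa}m_am'_a\,t_{[a]c'}\Big)y_{c'}+O(\mathcal E), \tag{5.9}$$

where $\mathcal E=n^{o(1)}\big(n^{-1/2}+n^{-1/20}\mathcal Q\big)$.

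By (5.3), $n\sum_{a\in c}|m_am'_a|\le(1+o(1))/r$. Taking $A'=E_c$ in (5.9) and using (5.1), we find $\max_c|y_c|=O(\mathcal E)$. Then (5.9) gives $\mathbb E\operatorname{Tr}A'Z=O(\mathcal E)$ for every $A'$.

Finally,

$$\|\Gamma A\Gamma^T\|_{\rm HS}^2=\operatorname{Tr}\big(A^*\,|G(i\eta_0)|\,A\,|G(i\eta_0)|^T\big)$$

is monotone in each of the two positive factors. Apply (5.4) to both. This produces $O(\log^2n)$ traces of the form just estimated, and an error $\prec K^{-0.7}$. Hence

$$\mathcal Q\le n^{o(1)}\big(n^{-1/2}+n^{-1/20}\mathcal Q\big),$$

which proves the lemma. □

### 5.3. Proof of Proposition 5.1

**Adding a Gaussian component.** Let $\hat W$ be an independent Gaussian matrix with the same variances as $W$. Take it real for $\beta=1$, and with circular complex off-diagonal entries for $\beta=2$. Put

$$H(\tau)=D+\lambda\big(\sqrt{1-\tau}\,W+\sqrt\tau\,\hat W\big),\qquad0\le\tau\le\tau_*=n^{-9/10}.$$

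Lemma 5.2 applies uniformly in $\tau$, and so does Lemma 5.3 when $\beta=2$.

Differentiate $\mathbb E\,\Phi(H(\tau))$. Integrate by parts in $\hat W$ and expand to second order in $W$. The terms with equal second moments cancel, leaving

$$\frac d{d\tau}\mathbb E\,\Phi=-\frac{\mathbf 1_{\beta=2}}2\sum_{a\ne b}t_{ab}\,\mathbb E\,\partial_{ab}^2\Phi+\mathcal R, \tag{5.10}$$

where $\mathcal R$ is controlled by the third derivatives of $\Phi$ in single entries.

The Helffer–Sjöstrand formula writes $\operatorname{Tr}f(H)$ as an integral of $\operatorname{Tr}G(z)$ over a bounded set of $z$. The weight can be chosen to vanish to any fixed order on the real axis. On this set, for every $\eta\ge1$,

$$|G(z)|\le\frac{C\eta}{|\mathrm{Im}\,z|}\,|G(i\eta)|,\qquad|G(z)^2|\le\frac{|G(z)|}{|\mathrm{Im}\,z|}. \tag{5.11}$$

The weight absorbs the negative powers of $|\mathrm{Im}\,z|$.

Take $\eta=n^\varepsilon$ in (5.11) and use (5.5). Each third derivative of $\Phi$ in the entry $(a,b)$ is $\prec(\lambda\mu_a\mu_b)^3$. By (5.6), $|\mathcal R|\le n^{1/2+o(1)}$.

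The derivative $\partial_{ab}^2\Phi$ is $\Phi$ times an integral of terms $n\,(G(z)^j)_{ba}(G(z')^{j'})_{ba}$ with $j,j'\in\{1,2\}$. Summing over $a\in c$ and $b\in c'$ gives

$$n\operatorname{Tr}\big(E_{c'}G(z)^jE_c\,(G(z')^{j'})^T\big).$$

The added terms with $a=b$ cost only $n^{o(1)}$. Now take $\eta=\eta_0$ in (5.11). By Lemma 5.3, the sum in (5.10) is at most

$$Cn\eta_0^2\mathcal Q+n^{o(1)}\le n^{7/10+o(1)}.$$

Integrating over $\tau$,

$$|\mathbb E\,\Phi(H(\tau_*))-\mathbb E\,\Phi(H)|\le n^{-1/5+o(1)}. \tag{5.12}$$

**Relaxation.** We use the theorem of Landon, Sosoe and Yau [28, Theorem 2.2], in its real and complex versions. Let $V$ be a deterministic matrix of size $N_*$, with polynomially bounded norm and normalized Stieltjes transform $m_V$. Suppose that

$$c\le\mathrm{Im}\,m_V(E+i\eta)\le C\qquad\text{for }|E|\le g_+,\quad g_-\le\eta\le10,$$

where $N_*^{-1}\le g_-$ and $g_+\le N_*^{-\sigma}$. Suppose also that $N_*^\sigma g_-\le t\le N_*^{-\sigma}g_+^2$, for a fixed $\sigma>0$. Add to $V$ a GOE or GUE matrix with off-diagonal variance $t/N_*$. Then its correlation functions at $0$, unfolded by the density of the free convolution, converge to those of $\mathrm{Sine}_\beta$.

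In distribution,

$$H(\tau_*)=H'+\lambda\sqrt{c_0\tau_*/2}\;\mathcal G,$$

where $\mathcal G$ is an independent GOE or GUE matrix with unit off-diagonal variance, and Lemma 5.2 applies to $H'$. Let $N_*\asymp K$ be the dimension. Condition on $H'$ and take

$$V=H'/N_*,\qquad t=\frac{c_0n^{1/10}}{2N_*},\qquad g_-=\frac{n^{1/20}}{N_*},\qquad g_+=K^{-1/5}.$$

Here $m_V(z)=\operatorname{Tr}(H'-N_*z)^{-1}$. The regularity condition follows from Lemma 5.2 for $N_*\eta\le K^{0.9}$. For larger $\eta$ it follows from (4.1) and $\|H'-D\|\le K^{0.6}$. Both hold with probability tending to one.

The Stieltjes transform of the free convolution at $z$ is the fixed point of $w\mapsto m_V(z+tw)$. For small $z$, Lemma 5.2 shows that this map sends the disc $|w-i\pi|\le1$ into a disc of radius $o(1)$ about $i\pi$. The density at $0$ is therefore $1+o(1)$.

The sine processes are determined by their correlation functions. So the spectrum of $H(\tau_*)$ converges to $\mathrm{Sine}_\beta$. By (5.12), which holds for every $f$, so does the spectrum of $H$. □

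## 6. Proofs of Theorem 2.1 and Corollary 2.3

*Proof of Theorem 2.1.* We check that $\tilde H$ satisfies the assumptions of Section 5. Its entries are independent, bounded and centred. Their variances are positive because the kicks are admissible. The mean of $s_{cc'}$ over $c'$ equals $\sum_j\int g_j^2=1$.

In case (O), the matrix is real. In case (U),

$$t_{ab}=\sum_{j=1}^3\kappa_{ab}^{2(j-1)}\sum_l(c^\pm_{jl})^2,$$

where $\kappa_{ab}$ is now a cube root of unity. All three inner sums are positive. Hence $|t_{ab}|<s_{ab}$ whenever $\kappa_{ab}\neq1$, and (5.1) follows.

By Proposition 5.1 and Lemma 4.2, the spectrum of $H_K$ converges to $\mathrm{Sine}_\beta$. In particular, its counts in bounded intervals are tight. Lemma 4.1 transfers the convergence to $U'$, and hence to $U_p$. This holds along every sequence of values of $u$, so it also holds after averaging over $u$. □

*Proof of Corollary 2.3.* Let $h$ be a bounded continuous function of $N$ spacings. Let $f\geq0$ be continuous and compactly supported, with $\int f=1$. Then

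$$\frac1p\sum_jh(s_{j+1},\dots,s_{j+N})=\mathbb E\sum_{x_j\in\mathcal X_p}f(x_j)\,h(x_{j+1}-x_j,\dots,x_{j+N}-x_{j+N-1}).$$

By Theorem 2.1, the variable on the right converges in distribution. It is dominated by a multiple of $\sum f(x_j)$. That sum converges in distribution, and both it and its limit have mean one, so it is uniformly integrable. The expectations therefore converge, which proves the first assertion.

The capped power spectrum is a continuous function of finitely many such averages. The cap can be removed in the limit, because the spacings of $\mathrm{Sine}_\beta$ have finite second moment. □

## Appendix A. Proof of Proposition 2.2(i)

We use Heath-Brown's sieve result [18, §2]. Let $16\mid v$, and suppose that $u$ and $(u-1)/2$ are integers coprime to $v$. Then there are $\alpha>1/4$ and $\delta>0$ for which $\gg x/\log^2x$ primes $p\le x$ with $p\equiv u\pmod v$ have the following property. The number $(p-1)/2$ is either prime, or a product $q_1q_2$ of primes with $p^\alpha\le q_1\le p^{1/2-\delta}$.

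Choose $u\equiv3\pmod{16}$ and $u\equiv4\pmod{5\cdot13\cdot29}$. The three matrices have eigenvalues $\gamma_1,\gamma_2,\gamma_3$ that are units in $\mathbb Q(\sqrt5)$, $\mathbb Q(\sqrt{13})$ and $\mathbb Q(\sqrt{29})$. These units are multiplicatively independent. By quadratic reciprocity, the chosen primes split in all three fields.

A prime with $\mathrm{ord}_p(B)\le y$ divides $\prod_{j\le y}\det(B^j-1)$, so there are $O(y^2)$ such primes. After discarding $O(x^{1-2\delta})$ primes, all three orders exceed $2x^{1/2-\delta}$. If $(p-1)/2$ is prime, all three indices are then at most $2$.

Otherwise, all three orders are divisible by $q_2$. If none is divisible by $q_1$, the reductions of the $\gamma_i$ generate a group of order at most $y=x^{1-\alpha}$. By the pigeonhole principle, $p$ then divides the nonzero norm of some

$$\gamma_1^{e_1}\gamma_2^{e_2}\gamma_3^{e_3}-1,\qquad0<\max|e_i|\le y^{1/3}.$$

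There are $O(y)$ such norms, each with $O(y^{1/3})$ prime factors. This case therefore involves $O(x^{4(1-\alpha)/3})=o(x/\log^2x)$ primes.

For every remaining prime, one of the three matrices has $m_p\le2$. One of them must do so infinitely often. □
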